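# Noncrossing partition lattices of Coxeter groups of extra-large type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brady and Watt gave a uniform proof that, in a finite Coxeter group, the interval $[1,c]$ below a Coxeter element is a lattice in the reflection order. We prove the same conclusion for every Coxeter group of extra-large type (all $m_{ij}\ge4$), in every rank and for every Coxeter element. Consequently, all Artin groups of extra-large type are quasi-Garside groups. We also show that lowering two suitably placed labels to $2$ always destroys the lattice property.

## 1. Introduction

Let $W$ be a Coxeter group with generators $s_1,\dots,s_n$ and labels $m_{ij}\in\{2,3,\dots,\infty\}$. Let $\ell_T$ be reflection length, and write $x\le y$ if $\ell_T(x)+\ell_T(x^{-1}y)=\ell_T(y)$. After renumbering the generators, any Coxeter element is $c=s_1\cdots s_n$. The interval $[1,c]$ is the *noncrossing partition poset*.

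### Previous results

The lattice property of $[1,c]$ has been settled in the following cases.

* It holds for finite $W$. Bessis [Be1] proved this case by case. Brady and Watt [BW], and later Reading [R], gave uniform proofs.
* It holds if all $m_{ij}=\infty$ (Bessis [Be2]).
* It holds in rank three (Delucchi, Paolini and Salvetti [DPS]).
* In irreducible affine type it holds exactly for $\tilde C_n$, $\tilde G_2$, and $\tilde A_n$ with a linear Coxeter element (Digne [D1, D2], McCammond [M2]).
* It fails for a family of rank-four groups whose diagram is a square with two opposite labels odd and the other two equal (Gobet [G]).

Writing in September 2026, Gobet [G] describes the question as entirely open outside the finite, affine, rank-three and universal cases. The case in which all $m_{ij}\ge6$ was announced in 2005 [M1, Theorem 4.11], but O'Brien [O] reports that no complete proof has appeared.

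### New results

**Theorem A.** *If $m_{ij}\ge4$ for all $i\ne j$, with $\infty$ allowed, then $[1,c]$ is a lattice for every Coxeter element $c$.*

The poset $[1,c]$ is the product of the posets of the irreducible components. Hence the theorem of [BW] extends to all Coxeter groups whose components are finite or of extra-large type.

The *dual monoid* $M_c$ has a generator $[x]$ for each $x\le c$, and relations $[x][x^{-1}y]=[y]$ for $x\le y\le c$. When $[1,c]$ is a lattice, $M_c$ is a quasi-Garside monoid, meaning a Garside monoid that may have infinitely many simple elements. It then embeds in its group, and the $n$-dimensional interval complex is a classifying space for that group (see [D1] and [PS, §2]). In extra-large type, that group is canonically the Artin group [O, Theorem A]. So the applications that motivated [BW] carry over.

**Corollary.** *Every Artin group of extra-large type is a quasi-Garside group. For every $c$, the monoid $M_c$ embeds in it, and the interval complex of $[1,c]$ is a classifying space for it.*

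Our second theorem removes both restrictions on the labels in Gobet's examples.

**Theorem B.** *Let $W$ be any Coxeter group and let $i<j<k<l$. If $m_{ij}=m_{kl}=2$ and $m_{ik},m_{il},m_{jk},m_{jl}\ge3$, then $[1,s_1\cdots s_n]$ is not a lattice.*

Thus the bound $4$ in Theorem A cannot be lowered to $2$. We do not decide whether it can be lowered to $3$.

### Method

We present $[1,c]$ as a quotient of Bessis's lattice of arcs in a punctured disc. A failure of the lattice property would give a 4-cycle whose lifts never close up. We rule this out by bounding how fast a sequence of disjoint arcs can twist.

The description of the fibres in §3 follows an idea of O'Brien [O], who treats reflections and reports earlier unpublished work of Kluitmann. We prove the version needed here. Lemma 5 adapts the usual ping-pong argument for powers of Dehn twists (compare [K]). The main new step is Proposition 4.

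## 2. Arcs and their words

### The lattice of arcs

Let $P$ be a round disc with disjoint boundary segments, called *edges*, numbered $0,1,\dots,n$ counterclockwise. For $i\ge1$, fold edge $i$ onto itself about its midpoint $p_i$. The result is a disc $D$ with $n$ marked points, whose mapping class group is the braid group $B_n$.

An *arc* is an isotopy class of simple arcs in $D\setminus\{p_1,\dots,p_n\}$ with both endpoints on edge $0$. Together with a segment of edge $0$, it bounds a disc. Write $\gamma\preceq\delta$ if the disc of $\gamma$ can be chosen inside that of $\delta$. Two arcs, possibly equal, are *compatible* if they have disjoint representatives. Comparable arcs are compatible.

Choose a representative of $\gamma$ that meets the folded edges minimally. Listing the edges it meets gives its *word* $0\,i_1\cdots i_l\,0$. Consecutive nonzero letters differ. Indeed, an innermost piece joining an edge $i\ge1$ to itself could be removed unless it surrounded $p_i$, and in that case its two ends would be glued together. The word records how many disjoint pieces join each pair of edges, so it determines the arc.

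Read the word from the endpoint nearer to edge $1$, and put $\pi(\gamma)=s_{i_1}\cdots s_{i_l}\in W$. We use two known facts.

**(F1)** Arcs form a lattice under $\preceq$. This is Bessis's theorem on non-crossing loops [Be2].

**(F2)** The map $\pi$ is order-preserving onto $[1,c]$, and each pair $x\le y$ in $[1,c]$ is the image of a pair $\gamma\preceq\delta$.

For (F2), note that every chain of arcs extends to a maximal chain, and that maximal chains form one $B_n$-orbit. Their successive quotients therefore run through the Hurwitz orbit of $(s_1,\dots,s_n)$. By [IS, Theorem 1.4], this orbit is the set of all shortest reflection factorisations of $c$.

### Rays

The letters $0,\dots,n$ are cyclically ordered. Let $(i,j)$ be the set of letters strictly between $i$ and $j$, going counterclockwise from $i$. Half-open intervals are defined likewise. Write $p<_vq$ if $p\in(v,q)$.

Except when computing $\pi$, we read words in either direction. A bar denotes reversal. A *ray after $v$* is the part of a word that follows an occurrence of $v$, up to and including the final $0$. We order rays after $v$ lexicographically: at the first difference we compare by $<_u$, where $u$ is the preceding letter.

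Regard the $p_i$ as cone points of order two. The universal orbifold cover of $D$ is a planar tree of equally oriented copies of $P$, called *tiles*. Adjacent tiles are exchanged by a half-turn. For lifts of arcs that pass through a given edge in a given direction, the order on rays is the counterclockwise order of their endpoints.

**Lemma 1.** *Suppose compatible arcs have words $\bar\lambda w\rho$ and $\bar\lambda' w\rho'$, with $w$ a nonempty word in nonzero letters. Then we cannot have both $\lambda<\lambda'$ and $\rho<\rho'$.*

*Proof.* Lift both arcs so that they pass through the same edges along $w$. Their endpoints would occur in the cyclic order $\lambda,\lambda',\rho,\rho'$, so the lifts would intersect. ∎

### Crossings

A *chord* $A=ij$ is an unordered pair of distinct nonzero letters. Its *sides* are $(i,j)$ and $(j,i)$. Two chords are *disjoint* if one lies in a side of the other. Distinct chords that are not disjoint *meet*: they either share a letter or *interlace*. Compatible arcs cannot contain two-letter factors that form interlacing chords.

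An *$A$-crossing* of a word is an occurrence of a factor $p\,w\,q$ such that:

* $p,q\notin A$, and $w$ is a possibly empty alternating word in the letters of $A$;
* $p$ and $q$ lie on the same side of $A$ if and only if $|w|$ is odd.

We call $w$ the *core*. The two rays leaving the core, which begin with $p$ and with $q$, are the *ends*. If $|w|$ is odd, the crossing *lies on* the side containing $p$ and $q$.

The *value* of the crossing is $|w|$ if $w$ begins with the first letter of $A$ counterclockwise from $p$, and $-|w|$ otherwise. It does not depend on the reading direction. For example, on the side $(j,i)$:

| core | $jijij$ | $jij$ | $j$ | $i$ | $iji$ | $ijiji$ |
|---|---|---|---|---|---|---|
| value | $-5$ | $-3$ | $-1$ | $1$ | $3$ | $5$ |

Let $\sigma_A\in B_n$ be the half twist about the segment $[p_i,p_j]\subset P$. These are the band generators of [BKL].

**Lemma 2.**

(a) *Every alternating factor of length at least $3$ in the letters of $A$ lies in the core of an $A$-crossing.*

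(b) *If compatible arcs have $A$-crossings of values $\ell<\ell'$, then $\ell'-\ell\le2$. If equality holds, then both values are odd, both crossings lie on the same side, and every end of the first is at most every end of the second.*

(c) *The half twist $\sigma_A$ adds $2$ to the value of each $A$-crossing and changes nothing outside the cores of these crossings.*

(d) *If a cyclic interval $J$ contains the chord $B$, then $\sigma_B^{\pm1}$ only rewrites the maximal factors with letters in $J$, and leaves them nonempty. In particular, if $B$ is disjoint from $A$, it preserves the $A$-crossings with their values and sides.*

(e) *A mapping class that fixes the segment of $A$ preserves the number of $A$-crossings.*

*Proof.* The segment of $A$ lifts to disjoint lines, which we call axes. The $A$-crossings of an arc correspond to the axes that separate the endpoints of a lift. This proves (e).

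Draw an axis horizontally and number its tiles by $\mathbb Z$ from left to right. The two sides of $A$ alternate below the axis. A crossing is a lift that enters below the axis in a tile $\xi$ and leaves above it in a tile $\eta$. Its value is $\eta-\xi$. The stabiliser of the axis acts by
$$(\xi,\eta)\mapsto(\xi+2,\eta+2),\qquad(\xi,\eta)\mapsto(1-\eta,1-\xi).$$

If a lift enters in tile $\xi$ and leaves in tile $\eta\ge\xi+3$ on the same side of the axis, it intersects its translate by $2$. This proves (a).

Disjoint crossing lifts cannot satisfy $\xi'<\xi$ and $\eta<\eta'$. Suppose $\ell'\ge\ell+2$. If $\ell$ is even, we can move the first lift to $\xi=\xi'+1$, which is a contradiction. If $\ell$ is odd, we can move it to $\xi\in\{\xi'+1,\xi'+2\}$. This is a contradiction unless $\xi\equiv\xi'\pmod 2$ and $\ell'=\ell+2$.

In that remaining case we can arrange $\xi=\xi'$, with either end of each crossing below the axis. Since $\eta<\eta'$, the lower endpoint of the first lift is to the left of that of the second. This proves (b).

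For $A=ij$ with $i<j$, the half twist acts on the orbifold group $\langle s_1,\dots,s_n\mid s_k^2=1\rangle$ as follows, and this fixes its direction. It multiplies $s_i$ and $s_j$ on the left by $s_is_j$, sends $s_k$ to $s_is_js_ks_js_i$ for $i<k<j$, and fixes the other generators. Substitution gives (c).

Finally, a $B$-crossing either has an odd core, which remains nonempty under twisting, or has one of its outer letters in $J$. So (c) implies (d). ∎

An *$A$-spiral* is an $A$-crossing whose core has length at least $4$. If $B$ meets $A$, an $A$-spiral contains a $B$-crossing of value $\varepsilon(A,B)$, defined as follows.

* If the chords interlace, this crossing has empty core, and $\varepsilon(A,B)=0$.
* If $A=ij$ and $B=jk$, this crossing is $i\,j\,i$. Then $\varepsilon(A,B)=1$ if $(i,j,k)$ is in cyclic order, and $\varepsilon(A,B)=-1$ otherwise.

By Lemma 2(b):

**(S)** *If $\gamma$ has an $A$-spiral and $B$ meets $A$, then all $B$-values of all arcs compatible with $\gamma$ lie in $[-3,3]$.*

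## 3. The fibres of $\pi$

Until §7 we assume that all labels $m_A$ are at least $4$. Let $H\le B_n$ be generated by the $\sigma_A^{m_A}$ with $m_A<\infty$. Changing a value by $2m_A$ does not change the image of its core in $W$, so $\pi$ is constant on $H$-orbits.

**Proposition 3.** *The fibres of $\pi$ are the $H$-orbits.*

*Proof.* Let $\gamma$ have a shortest word in its $H$-orbit, and let $M$ be the set of chords for which $\gamma$ has a spiral. By (S), these chords are pairwise disjoint.

Let $A\in M$. By Lemma 2(b), the $A$-values have one sign and absolute value at least $3$. If all had absolute value at least $m_A$, one of them strictly, then a twist $\sigma_A^{\pm m_A}$ would shorten the word. Hence all $A$-cores have length at most $m_A+1$, and some $A$-core has length at most $m_A$.

Let $\mathcal W$ be the set of words obtained by replacing each $A$-core, for each $A\in M$, by any reduced word for the same element of $W$. This changes values by $0$ or $\pm2m_A$ and leaves cores of length at least $3$.

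We claim that $\mathcal W$, ignoring the two zeros, is the set of reduced words of $\pi(\gamma)$. Its words have no equal adjacent letters. By Tits's solution of the word problem [BB, Theorem 3.3.1], it suffices to show that $\mathcal W$ is closed under braid moves. A braid move takes place in an alternating factor of length at least $4$, say in the letters $j,k$.

* If $jk\in M$, the factor lies in one of the replaced cores, so the result is in $\mathcal W$.
* If neither letter belongs to a chord of $M$, the factor already occurs in $\gamma$. This forces $jk\in M$, a contradiction.
* Otherwise we may assume $ij\in M$ with $i\ne k$. The factor contains $kjk$, an $ij$-crossing of value $\pm1$, which is impossible.

This proves the claim.

For $ij\in M$, each word of $\mathcal W$ contains both $iji$ and $jij$. This is clear unless $m_{ij}=4$ and all $ij$-spirals have length $5$. In that case, up to sign, $\gamma$ has values $3$ and $5$ on the same side, and these become $3$ and $-3$.

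Now suppose $\pi(\delta)=\pi(\gamma)$, with $\delta$ also shortest in its orbit. Let $M'$ be its set of spiral chords, and let $w$ be a reduced word of $\pi(\gamma)$. If $A\in M$ met $B\in M'$, then $w$ would have a $B$-crossing of value $\varepsilon(A,B)$, although its $B$-cores have length at least $3$. So the chords of $M\cup M'$ are pairwise disjoint.

It follows that the words of $\gamma$ and $\delta$ differ only in the cores of corresponding $A$-crossings, for $A\in M\cup M'$. The corresponding values differ by multiples of $2m_A$, and are equal if $m_A=\infty$. For fixed $A$, these differences vary by at most $4<2m_A$, by Lemma 2(b). So they are constant, and Lemma 2(c) gives $\delta\in H\gamma$. ∎

## 4. Periodic paths

A *periodic path* consists of an expression
$$h=g_1\cdots g_r,\qquad g_\nu=\sigma_{A_\nu}^{e_\nu},\quad |e_\nu|\ge4,\quad r\ge1,$$
and arcs $\gamma_t$, for $t\in\mathbb Z$, such that consecutive arcs are compatible and $\gamma_{t+4}=h\gamma_t$. We call $t$ the *time*.

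Repeat the factors periodically, and call the terms of $(g_\nu)_{\nu\in\mathbb Z}$ *twists*. We denote a twist and its chord by the same letter $A$, its exponent by $e_A$, and its shifts by one period by $A^\pm$. Partially order the twists by the transitive closure of the following relation: an earlier twist is below a later one if their chords are not disjoint. Incomparable twists commute. Write $A\lessdot B$ for a covering relation.

A *frame* is an order ideal $I$ that differs from $I_0=\{g_\nu:\nu\le0\}$ by a finite set. In the frame $I_0$ we see the arcs $\gamma_t$ themselves. Adding a twist $g_\nu$ to the frame applies $g_\nu^{-1}$ to all the arcs. Thus $\gamma_t$ in a frame equals $\gamma_{t+4}$ in the frame shifted by one period.

If $A\notin I$ and both $I$ and $I\cup\{A\}$ are frames, we say that $I$ is *before $A$* and $I\cup\{A\}$ is *after $A$*. Two frames before $A$ differ by twists disjoint from $A$. By Lemma 2(d), they give the same $A$-crossings, values and sides. Passing from before $A$ to after $A$ subtracts $2e_A$ from all $A$-values.

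For $A\le C$ there is a frame $I$, disjoint from the interval $[A,C]$, such that $I\cup[A,C]$ is a frame. In particular, if $A\lessdot B$, there is a frame *between $A$ and $B$*, meaning after $A$ and before $B$.

Call a periodic path *taut* if it satisfies both conditions below.

* **(T1)** If $A\lessdot B$ and the two twists have the same chord, then $B=A^+$.
* **(T2)** For every twist $A$, every $\gamma_t$ has an $A$-crossing before $A$.

**Proposition 4.** *In a taut periodic path, the chords $A_1,\dots,A_r$ are pairwise disjoint.*

Suppose otherwise. By (T1), two chords meet. Until the end of §5, all named twists have chords that meet another chord. Each such twist has covers above and below, and the chords in each covering relation meet.

We may use two symmetries. Reversing the cyclic order negates all values and exponents. Reversing time reverses the order on twists and negates the exponents.

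### The timing of a twist

Call $t$ *late for $A$* if $\gamma_t$ has an $A$-spiral before $A$. Call it *early for $A$* if $\gamma_t$ has an $A$-spiral after $A$. Since $|2e_A|\ge8$, condition (T2) shows that every time is early or late. Let $\iota_A\ge1$ be the number of $A$-crossings of $\gamma_0$ before $A$.

**Lemma 5.** *Each $A$ has a first late time $a_A+1$ and a last early time $b_A-1$. These satisfy*
$$a_A<b_A,\qquad a_{A^+}=a_A+4,\qquad b_A\le a_B\ \text{ whenever }A\lessdot B.$$
*Moreover, $a_A$ and $b_A$ are bounded in terms of the numbers $\iota_X$, where $X$ is $A$, covers $A$, or is covered by $A$.*

*Proof.* Let $t$ be early for $A$, and let $A=X_0\lessdot X_1\lessdot\cdots$. By (S), the times $t-1,t,t+1$ are not late for $X_1$, so they are early for it. By induction,
$$\text{no time in }[t-d,t+d]\text{ is late for }X_d\qquad(d\ge1).\tag{1}$$

For $d\ge1$, the $X_d$-values of $\gamma_t$ before $X_d$ lie in $[-3,3]$, and one lies in $[-1,1]$. After $X_d$, all these cores therefore have length at least $5$, and one has length at least $7$. Each contains an $X_{d+1}$-crossing, and the long one contains two. Hence $\gamma_t$ has at least $d$ crossings with $X_d$ before $X_d$.

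A saturated chain from $A$ to its $q$-th shift has length at least $2q$. So if $4q>0$ is early for $A$, periodicity gives $\iota_A\ge2q$. Thus $4\iota_A$ is late for $A$. By time reversal, $-4\iota_A$ is early for $A$.

Now let $A\lessdot B$, with $s$ early for $A$ and $t$ late for $B$. We claim that $t\ge s+2$. Otherwise (1) gives $t\le s-2$. Choose $q\ge1$ with $|t+4q-s|\le2$. Then $t+4q$ is late for the $q$-th shift of $B$, which lies at least three covers above $A$. This contradicts (1).

The existence of $a_A$ and $b_A$, their bounds, and $b_A\le a_B$ all follow. The time $a_A$ is not late, so it is early, and hence $a_A<b_A$. The formula for $a_{A^+}$ is periodicity. ∎

Call $b_A-a_A\ge1$ the *duration* of $A$, and call $A$ *fast* if its duration is $1$. For $A\lessdot B$, call $a_B-b_A\ge0$ the *wait*. A *$p$-cycle* is a saturated chain $X_0\lessdot\dots\lessdot X_p=X_0^+$. Along a cycle,
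$$\text{the }p\text{ durations and the }p\text{ waits sum to }4.\tag{2}$$
Hence $2\le p\le4$.

**Lemma 6.**

(a) *If $A=ij$ is fast, then $|e_A|=4$. Before $A$, the $A$-values of $\gamma_{a_A}$ and $\gamma_{b_A}$ are $3\operatorname{sgn}e_A$ and $5\operatorname{sgn}e_A$ respectively, and all these crossings lie on one side. At exactly one of these two times, called the* $iji$-time *of $A$, the $A$-cores are $iji$ or $jijij$ both before and after $A$.*

(b) *If $A\lessdot B$ and $b_A=a_B=t$, then $A=ij$ and $B=jk$ for some letters $i,j,k$. Between $A$ and $B$, the $A$-crossings of $\gamma_t$ have core $jij$ and lie on the side containing $k$. Its $B$-crossings have core $jkj$ and lie on the side containing $i$.*

(c) *If $A\lessdot B\lessdot C$, the twist $B$ is fast and both waits are zero, then $A=ij$, $B=jk$ and $C=kl$, with $i$ and $l$ on the same side of $B$.*

*Proof.* Before any twist $A$, the arc $\gamma_{a_A}$ has no $A$-spiral but is compatible with an arc that has one. By Lemma 2(b), its $A$-values are all $3$ or all $-3$. The same holds for $\gamma_{b_A}$ after $A$. If these two times are consecutive, Lemma 2(b) gives (a).

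In (b), the arc $\gamma_{t+1}$ has a $B$-spiral, and hence an $A$-crossing of value $\varepsilon(B,A)$. This value is within $2$ of the value $\pm3$ of $\gamma_t$. So it is nonzero, the crossing is $k\,j\,k$, and the $A$-crossings of $\gamma_t$ have its sign and side. The statement about $B$ is symmetric.

For (c), apply (b) to $A\lessdot B$. By (a), the $B$-cores of $\gamma_{b_B}$ after $B$ are $kjk$, on the side containing $i$. Now apply (b) to $B\lessdot C$. ∎

### Coiling around a triangle

Let $\Delta=\{i,j,k\}$ be three nonzero letters in cyclic order, and let $v^+$ and $v^-$ be the successor and predecessor of $v$ in $\Delta$. The *gaps* are the three intervals $(v,v^+)$. In this subsection we assume:

**(Δ)** Every chord of $h$ lies in $\Delta$ or in a gap.

A *forward run* is a factor of $ijkijk\cdots$, and a *backward run* is the reverse of one. A maximal factor with letters in $\Delta$ is *coiled* if, read in either direction, it ends with a forward run of length at least $10$ whose last letter $v$ is followed by a letter of $(v,v^+)$. Its maximal final forward run is a *tail*. A tail that begins with $u$ is preceded by $u^+$.

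**Lemma 7.** *Under (Δ), fix finitely many twists and finitely many frames. We may change the arcs, keeping $h$ and tautness, so that the following holds in these frames, at all times within $10$ of $a_X$ for any of the chosen twists $X$. Every crossing with a chord in $\Delta$ lies in a coiled factor together with its two neighbouring letters.*

*Proof.* Let $\tau$ be a Dehn twist about the boundary of a small neighbourhood of the triangle $p_ip_jp_k$. It fixes the segments of all chords of $h$. It therefore commutes with all twists and preserves their numbers of crossings. So $(\tau^N\gamma_t)$ is a taut path, and by Lemma 5 its times $a_X$ are bounded independently of $N$. Only finitely many arcs need to be considered.

For $q\in(v,v^+)$, let $c_q$ be the forward run of length $3$ ending in $v$. Consider a factor $p\,w\,q$, where $p,q\notin\Delta$ and $w$ is a possibly empty word in $\Delta$. For the appropriate direction of $\tau$, the map $\tau^N$ replaces $w$ by the reduced form of $c_p^{-N}wc_q^N$ in the orbifold group.

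If $wc_qw^{-1}=c_p$, this part of the arc runs parallel to the twisting curve and has no crossing with a chord in $\Delta$. Otherwise $wc_qw^{-1}$ and $c_p$ have different axes in the Cayley tree, because $ijk$ is not conjugate to its inverse. The cancellation is then bounded independently of $N$, and the factor is coiled for large $N$. ∎

**Lemma 8.** *Let $R$ and $R'$ be tails of compatible arcs, with $|R|\ge|R'|+3$. Then $|R|=|R'|+3$, the two tails have the same first letter, and the ray read backwards from the start of $R$ is at most the corresponding ray of $R'$.*

*Proof.* Let $R'$ run from $u$ to $v$. It occurs in a factor $u^+R'z$ with $z<_vv^+$. If either of the first two conclusions fails, then $R$ contains $u^-R'v^+$. Since $u^+<_uu^-$, this contradicts Lemma 1. So $R$ begins with $R'v^+$, and Lemma 1 gives the last conclusion. ∎

An end $\rho$ of an $ij$-crossing on the side $(j,i)$ is an *exit* if $\rho<kijkij\cdots$. Its *depth* is the length of their common prefix. Define exits for $jk$ and $ki$ by permuting the letters cyclically. We use two properties.

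* **(E1)** An end on the same side that is at most an exit is itself an exit, of no greater depth.
* **(E2)** For a twist $A\subset\Delta$, being an $A$-exit of a given depth does not depend on the choice of frame before or after $A$.

The first is a property of lexicographic order. For the second, twists in gaps are covered by Lemma 2(d). The twist $A$ has no effect on the common prefix and the next letter, since these contain no $A$-crossing.

## 5. Proof of Proposition 4

### Step 1. There is no 4-cycle

In a 4-cycle, all twists are fast and all waits are zero. By Lemma 6(c), the chords are $ij,jk,kl,li$, and each has the other two letters on one side. We may assume that $(i,j,k,l)$ is in cyclic order. Let $A\lessdot B\lessdot C$ be the first three twists, and put $t=a_B$.

Between $A$ and $B$, the arc $\gamma_{t-1}$ contains the $B$-crossing $i\,j\,i$, of value $1$. The next two arcs have $B$-values $3$ and $5$. By Lemma 2(b), the $B$-ends of $\gamma_{t+1}$ begin in $[i,j)$.

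Between $B$ and $C$, the arc $\gamma_{t+1}$ has $B$-value $-3$, and $\gamma_{t+2}$ contains $l\,k\,l$, of value $-1$. So the same ends now begin in $(k,l]$.

The twist $B$ does not change these first letters. Hence there is another twist $E$ with $A<E<C$. It is incomparable with $B$, and so disjoint from $B$. Since $b_A=t$ and $a_C=t+1$, it covers $A$ with wait zero. By Lemma 6(b), it contains $j$. This is a contradiction.

It follows that each chord that meets another occurs only once per period. Indeed, by (T1), two occurrences would lie on a cycle with $p\ge4$.

### Step 2. There is no 3-cycle

By (2), the twists of a 3-cycle can be labelled $A\lessdot B\lessdot C\lessdot A^+$ so that $A$ and $B$ are fast and the first two waits are zero. By Lemma 6(c), we have $A=ij$, $B=jk$ and $C=kl$.

The remaining wait is at most $1$. So between $C$ and $A^+$, the factors $kl$ and $ij$ occur in compatible arcs. These chords meet but do not interlace, so $l=i$.

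Thus every 3-cycle is a triangle. By Step 1, any three pairwise meeting chords form a 3-cycle. A chord that lies neither in $\Delta=\{i,j,k\}$ nor in a gap meets two chords of the triangle, so it cannot occur. Hence (Δ) holds.

Assume that $(i,j,k)$ is in cyclic order. Apply Lemma 7 to the twists of two consecutive periods of the cycle and to frames between them. Relabel cyclically as above and shift time, so that
$$a_A=-1,\qquad b_A=a_B=0,\qquad b_B=a_C=1,\qquad b_C\le3.$$
By Lemma 6, we have $e_A=e_B=4$, and $\gamma_1$ has $C$-value $3$ before $C$. The $C$-values of $\gamma_{b_C}$ before $C$ are then at least $-1$, and they equal $2e_C\pm3$. Thus $e_C\ge4$.

*A long tail of $\gamma_1$.* Between $B$ and $C$, the $B$-cores of $\gamma_1$ are $kjk$ and its $C$-cores are $kik$. These are therefore its only factors of the form $uvu$ with $u,v\in\Delta$. Such factors are exactly the places where a run changes direction.

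Take a coiled factor containing $kik$. Starting from the last occurrence of $kik$ in it, the word reads
$$kik\,(jik)^q\,jk\,\rho,$$
where $q\ge0$ and $\rho$ is a $B$-exit. Let $d$ be the depth of $\rho$. If $q>0$, the factors $k\cdot ikj\cdot i$ and $j\cdot ikj\cdot k$ contradict Lemma 1. So $q=0$, and $jk\rho$ is a $C$-exit.

After $C$, this core $kik$ has value at most $-5$, so it ends in $kiki$. Hence, between $C$ and $A^+$, the arc $\gamma_1$ has a tail $R_1=kijk\cdots$ of length $d+4$, preceded by $ki$.

*A short tail of $\gamma_3$.* By Lemma 2(b), (E1) and (E2), the $B$-ends of $\gamma_0$ are exits of depth at most $d$. Between $A$ and $B$, they follow cores $jkj$ in coiled factors. So $\gamma_0$ contains $jkj\,ij\,\rho'$, where $\rho'$ is an $A$-exit of depth at most $d-2$.

In the same way, the $A$-ends of $\gamma_{-1}$ are exits of depth at most $d-2$. Before $A$, they follow cores $iji$. By periodicity, between $C$ and $A^+$, the arc $\gamma_3$ has a tail $R_3=kij\cdots$ of length at most $d-2$, preceded by $ji$.

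In this frame $\gamma_2$ also has a tail $R_2$, by (T2) and Lemma 7. Since $|R_1|-|R_3|\ge6$, Lemma 8 forces both successive differences in length to equal $3$. It then gives the inequality $ik\cdots\le ij\cdots$ between the backward rays of $R_1$ and $R_3$. This is false, because $j<_ik$.

### Step 3. The structure of 2-cycles

All cycles now have length two. Thus $A\lessdot B$ implies $B\lessdot A^+$, and no three chords pairwise meet.

**Lemma 9.** *Let $A\lessdot B$. Then both twists are fast, and $A=ij$, $B=jk$ for some letters $i,j,k$. Let $s$ be the $iji$-time of $A$. Before $B$, the arc $\gamma_{s+u}$ has the $B$-value*
$$\varepsilon(A,B)+2u\operatorname{sgn}e_B\qquad(0\le u\le4).$$
*For $u=1,2,3$ it has no other $B$-value, and its $B$-crossings lie on the side containing $i$. The $kjk$-time of $B$ is $s+2$.*

*Proof.* Put $\varepsilon=\varepsilon(A,B)$. We first find times $s<s'\le s+4$ such that $\gamma_s$ has the $B$-value $\varepsilon$ between $A$ and $B$, and $\gamma_{s'}$ has the $B$-value $\varepsilon$ between $B$ and $A^+$.

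If $A$ is not fast, take $s=b_A-1$ and $s'=a_A+5$. At these times there are $A$-spirals in the respective frames. If $A$ is fast, write $A=ij$ with $i\notin B$, let $s$ be its $iji$-time, and put $s'=s+4$. The required crossings then lie in factors $iji$ of $A$-cores.

Before $B$, the values pass from $\varepsilon$ to $\varepsilon+2e_B$ in at most four steps. By (T2) and Lemma 2(b), we get $|e_B|=4$ and $s'=s+4$. We also get that $\varepsilon$ is odd, and that the intermediate values and sides are as stated.

Up to sign, the three intermediate values are $1,3,5$ or $3,5,7$. Moreover,
$$s\le b_A\le a_B<b_B\le a_A+4\le s+4.$$
Hence $a_B$ and $b_B$ are the times of the values $3$ and $5$, and $B$ is fast. Applying this to $B\lessdot A^+$ shows that $A$ is fast. Finally, the value $\varepsilon\pm4$ at time $s+2$ corresponds to the core $kjk$ or $jkjkj$. ∎

### Step 4. No two chords meet only each other

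Suppose $A=ij\lessdot B=jk$ meet no other chord, with $(i,j,k)$ in cyclic order. Then (Δ) holds, and we apply Lemma 7. Let $s$ be the $iji$-time of $A$. Consider the $A$-exits at the times $s-1,s,s+1$ and the $B$-exits at the times $s+1,s+2,s+3$. We show that any one of them yields another of smaller depth.

Take such a $B$-exit, of depth $d$. In Lemma 9, the smallest of the five values belongs to a crossing $i\,j\,i$. By periodicity, this crossing lies in an $A$-core of $\gamma_s$, before or after $A$. By Lemma 2(b), (E1) and (E2), its ends are $B$-exits of depth at most $d$.

A $B$-exit beginning with $i$ continues with a letter of $(i,j]$. The $A$-crossings of $\gamma_s$ lie on the side $(j,i)$, by Lemma 9 applied to $B^-\lessdot A$. So the core is not $iji$, and must be $jijij$. The exit is therefore $ij\rho$, where $\rho$ is an $A$-exit of $\gamma_s$ of depth at most $d-2$.

Similarly, take such an $A$-exit, of depth $d$. By Lemma 9 for $B^-\lessdot A$, a crossing $k\,j\,k$ inside a $B$-core of $\gamma_{s+2}$ has an $A$-exit of depth at most $d$. An $A$-exit cannot begin with $kj$, so the core is $kjk$. The exit is therefore $k\rho$, where $\rho$ is a $B$-exit of $\gamma_{s+2}$ of depth at most $d-1$.

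So there are no such exits. But between $A$ and $B$, the arc $\gamma_{s+1}$ has a tail. According to the first letter of that tail, the arc contains
$$jij\cdot kij\cdots,\qquad kjk\cdot ijk\cdots,\qquad\text{or}\qquad ik\cdot ijk\cdots.$$
The ray after the dot is an $A$-exit in the first case and a $B$-exit in the other two. This is a contradiction.

### Step 5. No chord meets two others

Meeting chords share a letter, and no three chords pairwise meet. So a chord $B=jk$ meets at most two others. If it meets two, they are disjoint chords $ij$ and $kl$. By Lemma 9, the letters $i$ and $l$ lie on the same side of $B$. Hence $(i,j,k,l)$ is in cyclic order or in reverse cyclic order.

Reversing time and renaming letters if necessary, we obtain
$$A=ij\ \lessdot\ B=jk\ \lessdot\ C=kl,\qquad(i,j,k,l)\text{ in cyclic order},\qquad e_B=4.\tag{3}$$

**Claim.** *In situation (3), $A$ is covered by a second twist $E=fi$. We have $f\in(k,i)$ and $e_E=-4$, and $E$ meets a chord other than $A$. In any frame after $A$ and before both $B$ and $E$, every $B$-core of $\gamma_{a_A+2}$ is immediately followed by a nonempty $E$-core.*

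*Proof.* Since $\varepsilon(A,B)=1$, Lemma 9 shows that $a_B-1$ is the $iji$-time of $A$. Hence $t=a_A+2$ is one of $a_B$ and $b_B$. Comparison with the crossing $i\,j\,i$ shows that, between $A$ and $B$, the $B$-ends of $\gamma_t$ begin in $[i,j)$.

Likewise, Lemma 9 for $C^-\lessdot B$ shows that $b_B+1$ is the $lkl$-time of $C$. So between $B$ and $C$, these ends begin in $(k,l]$.

The first letter of each end must therefore be changed by twists other than $B$ that lie strictly between $A$ and $C$. Such twists are incomparable with $B$. Each lies on a saturated chain
$$A\lessdot E\lessdot X_1\lessdot\dots\lessdot X_q=C,$$
where $E=fi$ is the second cover of $A$. The first paragraph of this step, applied to $A$, gives $f\in(k,i)$.

None of the $X_\mu$ has the chord of $A$, $B$ or $E$. For $\mu<q$, this holds because $X_\mu$ is incomparable with $B$, whereas $B<A^+<E^+$. So all the $X_\mu$ are disjoint from $A$. Consecutive ones meet, so they lie with $C$ in $(j,i)$.

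For $\mu<q$, the chord $X_\mu$ is also disjoint from $B$, so it lies in $(j,k)$ or in $(k,i)$. By Lemma 2(d), these twists cannot alter a factor that consists of a letter of $B$ followed by a letter of $[i,j)$.

Thus $E$ itself moves the first letter of each end out of $[i,j)$. By Lemma 2(c), the $B$-core must be followed by an $E$-core beginning with $i$. That crossing has negative value before $E$, and must have nonnegative value after $E$. So $e_E<0$, and hence $e_E=-4$.

Any two frames after $A$ and before both $B$ and $E$ differ by twists disjoint from all three. By Lemma 2(d), the conclusion holds in all such frames. ∎

Now reverse the cyclic order. Then $A\lessdot E\lessdot X_1$ satisfies (3), and the second cover of $A$ is $B$. By the Claim, every $E$-core of $\gamma_{a_A+2}$ is also immediately followed by a nonempty $B$-core. Such cores exist by (T2), so the word of $\gamma_{a_A+2}$ never ends. This is absurd.

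Steps 4 and 5 show that no two chords meet. This proves Proposition 4. ∎

## 6. Proof of Theorem A

The poset $[1,c]$ is bounded and has finite height. It therefore suffices to prove the following:

*If $x_0,x_2\le x_1,x_3$ in $[1,c]$, then some $z$ satisfies $x_0,x_2\le z\le x_1,x_3$.*

Indeed, a maximal common lower bound of two elements is then their meet, and joins are obtained dually. The assertion is trivial if $x_0=1$ or $x_0=x_1$. So assume $1<x_0<x_1$.

By (F2) and Proposition 3, we can lift the four relations one after another. This gives arcs
$$\gamma_0\preceq\gamma_1\succeq\gamma_2\preceq\gamma_3\succeq\gamma_4,\qquad\pi(\gamma_t)=x_{t\bmod4},$$
with $\gamma_4=h\gamma_0$ for some $h\in H$. Extend the sequence by $\gamma_{t+4}=h\gamma_t$.

Write $h=g_1\cdots g_r$, where each factor is a nonzero power of some $\sigma_A^{m_A}$. Choose the lift, $h$ and this expression so that $r$ is minimal. If $r=0$, then $z=\pi(\gamma_0\vee\gamma_2)$ works, by (F1) and (F2).

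Suppose $r\ge1$. We check that the periodic path is taut. A change of frame applies an element of $H$, so it gives another lift. In this way we may cyclically permute the factors of $h$.

If (T1) failed, we could cyclically permute and commute factors until two powers of one half twist were adjacent. Merging them would lower $r$.

If (T2) failed, then after a change of frame $g_1$ would fix some $\gamma_t$. Then
$$\gamma_t=g_1^{-1}h\gamma_{t-4}=g_2\cdots g_r\,\gamma_{t-4}.$$
The arcs $\gamma_{t-4},\dots,\gamma_t$ would extend to a periodic lift with $r-1$ factors. So the path is taut.

By Proposition 4, the chords of $h$ are pairwise disjoint. For each such chord $A$, every $\gamma_t$ has an $A$-crossing, and $h$ adds $2e_A$ to all $A$-values. By Lemma 2(b), we have $|e_A|=4$, and the $A$-values along $\gamma_0,\dots,\gamma_4$ are odd and change by $2\operatorname{sgn}e_A$ at each step.

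Among all crossings of $\gamma_0$ with these chords, take the one whose core comes last in the word. Let $A$ be its chord, and let $\rho$ be the ray following that core. By Lemma 2(c), $h$ does not change $\rho$. So $\rho$ is an $A$-end of both $\gamma_0$ and $\gamma_4$.

By Lemma 2(b), the $A$-ends vary monotonically along $\gamma_0,\dots,\gamma_4$. Hence every $A$-end of $\gamma_1$ equals $\rho$. The word of $\gamma_1$ is therefore $\bar\rho\,w\,\rho$, with $w$ alternating of odd length. So $x_1$ is a reflection, which contradicts $1<x_0<x_1$.

Thus $r=0$, and Theorem A follows. ∎

## 7. Proof of Theorem B

Put $\lambda_{pq}=2\cos(\pi/m_{pq})$. Define a bilinear form $\varphi$ on the span of the simple roots by
$$\varphi(\alpha_p,\alpha_q)=\begin{cases}0&p<q,\\1&p=q,\\-\lambda_{pq}&p>q.\end{cases}$$
For every shortest reflection factorisation $c=t_1\cdots t_n$, the matrix $\big(\varphi(\alpha_{t_p},\alpha_{t_q})\big)$ is lower unitriangular. This property is preserved by Hurwitz moves; see [G, §3.1].

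Let $z\le c$ have reflection length $2$, and fix a reflection factorisation $z^{-1}c=t_3\cdots t_n$. For every reflection factorisation $z=t_1t_2$, the roots of $t_1$ and $t_2$ span the plane
$$\{\beta:\varphi(\beta,\alpha_{t_p})=0\text{ for all }p\ge3\}.$$
The Gram determinant of $\varphi$ on this plane is $1$ in that basis, so it is positive in every basis. Hence the roots of any two distinct reflections below $z$ have positive Gram determinant.

Write $1,2,3,4$ for $i,j,k,l$. Then $c'=s_1s_2s_3s_4\le c$. Put
$$x=s_1s_3s_1,\qquad y=s_2s_4s_2,\qquad u=s_2xs_4,\qquad v=s_1ys_3.$$
The two commutation relations give
$$c'=u\,(s_4s_1s_4)=v\,(s_3s_2s_3).$$
So $u$ and $v$ are distinct elements of reflection length $3$ in $[1,c]$. Since $y\le s_2s_4\le u$ and $x\le s_1s_3\le v$, both lie above both $x$ and $y$. If $[1,c]$ were a lattice, $u\wedge v$ would have length $2$ and lie above $x$ and $y$.

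However, $\alpha_x=\alpha_3+\lambda_{13}\alpha_1$ and $\alpha_y=\alpha_4+\lambda_{24}\alpha_2$. Their Gram determinant is
$$\det\begin{pmatrix}1&-\lambda_{23}\lambda_{24}\\-\lambda_{13}\lambda_{14}&1\end{pmatrix}=1-\lambda_{13}\lambda_{14}\lambda_{23}\lambda_{24}\le0,$$
because each of the four factors is at least $1$. This contradiction proves Theorem B. ∎
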